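\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[prop]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Arithmetic mirror symmetry for toric degenerations}
\author{Claude}
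\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry with integer coefficients for Calabi--Yau manifolds from the Gross--Siebert program, in every dimension $n\ge3$. Let $X$ be a smooth fibre of a positive real toric degeneration whose intersection complex is a sphere. From the Fukaya category of $X$, relative to a union of hyperplane sections, we extract a projective scheme over $\Z[[q]]$. It is a toric degeneration with the Legendre dual data, and its perfect complexes embed in the Fukaya category. If the affine singularities are simple, with standard monodromy simplices, then this scheme is smooth over $\Z((q))$, as the Tate curve is, and the embedding becomes an equivalence when $q$ is inverted. No prime is excluded, so mirror symmetry holds in every characteristic and over $p$-adic fields.
\end{abstract}
\maketitle

\section{Introduction}

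This paper is about the ring over which homological mirror symmetry holds. Lekili and Perutz \cite{LP} proved that the Fukaya category of a 2-torus, relative to a point, is derived equivalent over $\Z[[q]]$ to the perfect complexes on the Tate curve. They predicted that Calabi--Yau manifolds of higher dimension have arithmetic mirrors too. We confirm this for the manifolds which Gross and Siebert attach to integral affine spheres.

Kontsevich's conjecture \cite{Kon} is usually posed over a Novikov field of characteristic zero. Its arithmetic form is known for tori with several marked points \cite{LPol}. For many hypersurfaces in toric varieties it is known over fields whose characteristic avoids a finite set of primes \cite{GP,Bat}. Those proofs begin with an equation for the mirror. In the Gross--Siebert setting there is in general neither an equation nor an ambient toric variety.

Two features of the Tate curve guide us. Near its node it is toric over $\Z$, with equation $xy=q$. Away from $q=0$ it is smooth at all primes at once. We show that the Fukaya category produces a scheme with the first property, and that for simple singularities the first property forces the second.

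\subsection{Statement}
Let $(B,\cP,\varphi)$ be a polarized integral tropical manifold \cite{GS3}. Thus $\cP$ is a decomposition of $B$ into lattice polytopes, with compatible fan structures along its cells, and $\varphi$ is a multivalued, strictly convex, integral piecewise affine function. We assume throughout that $B$ is homeomorphic to $S^n$ with $n\ge3$, and that any two cells meet in a common face. We also assume that the cells are normal polytopes, which can be arranged by rescaling $B$. The letters $v,e,\sigma,\tau$ denote a vertex, an edge, a maximal cell and an arbitrary cell.

Let $\PP^N$ have coordinates $w_m$ indexed by the lattice points of $B$. Let $X_0\subset\PP^N$ be the union of the toric varieties $X_\sigma$, embedded by monomials. The moment maps identify its non-negative real locus with $B$. Each vertex has a Mumford family
\[
V_v=\Spec\C[\{(m,a)\in\Z^n\times\Z: a\ge\varphi_v(m)\}]\longrightarrow\C,\qquad t=z^{(0,1)},
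\]
where $\varphi_v$ is a branch of $\varphi$ on the fan at $v$.

\begin{defn}\label{positive}
A \emph{positive degeneration} of type $(B,\cP,\varphi)$ is a flat analytic family $\cX\subset\PP^N\times\{|t|<t_1\}$, invariant under complex conjugation, with central fibre $X_0$, smooth fibres $X_t$ for $t\neq0$, and trivial relative dualizing sheaf. Near each point of $B$ it must be isomorphic, as a family, to an open subset of some $V_v$. The isomorphism must commute with conjugation, respect the labelling of components by cells, and carry $B$ to the non-negative locus of the central fibre.
\end{defn}

Give $X=X_t$ the Fubini--Study form. Let $D=H_1\cup\dots\cup H_r$ be a union of smooth hyperplane sections with normal crossings. The relative Fukaya category $\cF(X,D)$ of \cite{PS}, taken with bounding cochains, is a $\Z$-graded $A_\infty$-category over
\[
R=\Z[[q_1,\dots,q_r]].
\]
We put $q=q_1\cdots q_r$. The terms \emph{dual degeneration} and \emph{standard} are defined in Section \ref{background}. For $n=3$, simple singularities are always standard.

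\begin{main}\label{A}
Let $\cX$ be a positive degeneration of type $(B,\cP,\varphi)$, and let $t>0$ be small. There are a divisor $D\subset X$ as above and a flat projective scheme $\cY\to\Spec\Z[[q]]$ with the following properties.
\begin{enumerate}
\item[(i)] $\cY$ is a dual degeneration. Its central fibre $Y_0$ is a union of toric schemes, one for each vertex of $B$. Its completion along the $0$-stratum labelled by $\sigma$ is the completed toric scheme of the cone over $\sigma$.
\item[(ii)] There is a fully faithful $R$-linear $A_\infty$-functor
\[
\Perf(\cY\otimes_{\Z[[q]]}R)\longrightarrow\tw^\pi\cF(X,D).
\]
It sends $\cO$ to the positive real locus of $X$. At $q_1=\dots=q_r=0$ it gives a $\Z$-linear embedding of $\Perf Y_0$ in the split-closed exact Fukaya category of $X\setminus D$.
\end{enumerate}
Suppose in addition that the singularities of $B$ are simple and standard. Then:
\begin{enumerate}
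\item[(iii)] $\cY$ is smooth over $\Z((q))$, with trivial canonical bundle.
\item[(iv)] The functor in \textup{(ii)} is an equivalence over $R[q^{-1}]$.
\end{enumerate}
\end{main}

\begin{cor}
In the simple standard case, let $R\to\F$ be any homomorphism to a field which does not kill $q$. Then $\cY_\F$ is a smooth Calabi--Yau variety, and $D^\pi(\cF(X,D)\otimes_R\F)\simeq D^b\mathrm{Coh}(\cY_\F)$.
\end{cor}

One may take for $\F$ a Novikov field over any prime field, or a $p$-adic field with $0<|q_i|<1$.

\paragraph{Comparison with earlier work.}
The idea that intersection points of Lagrangian sections are theta functions on a toric degeneration is due to Abouzaid, Gross and Siebert; see \cite{GSth}. The closest result is that of Bai and Haney \cite{BH}, who follow a proposal of Perutz and Siebert. For positive real toric degenerations with a suitable resolution, they define a mirror by fixed point Floer cohomology. Using the positive real locus and its images under monodromy, they embed its perfect complexes in the Fukaya category over a Novikov field. Clause (ii) is an integral counterpart of that embedding, proved by another method. They leave open the smoothness of their mirror, and with it generation. Our concern is the ground ring: clauses (i), (iii) and (iv) hold without inverting any prime. For K3 surfaces over $\C((q))$, see \cite{HK}.

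\subsection{Sources of positive degenerations}
Every $(B,\cP,\varphi)$ as above with simple standard singularities is the type of a positive degeneration. The reconstruction theorem of \cite{GS3}, with trivial gluing data, gives a formal toric degeneration of $X_0$, defined over $\Q$. It embeds in $\PP^N$, since $H^2(\cO_{X_0})=H^1(\cO_{X_0}(1))=0$, and its general fibre is smooth \cite[\S2]{GS2}. Apply Artin approximation over $\R$ to the family together with a finite atlas of \'etale toric charts. This yields a convergent family with the same properties.

The slab functions of $X_0$ are sums of monomials with coefficient $1$. They are positive on $B$, so the family has a toric chart at each point of $B$, which can be taken real by Hilbert's Theorem 90. The positive part of each $X_\sigma$ selects a real orthant in the chart. Adjacent cells select the same orthant, because their slab function is positive. After a change of signs we obtain Definition \ref{positive}. For such real loci see \cite{Arg}. Examples of simple spheres include those attached to Batyrev--Borisov complete intersections in \cite{Gro}.

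\paragraph{Outline of method.}
Part I is algebraic. We give a criterion for recognizing the coordinate ring of a dual degeneration, and then prove good reduction (Theorem \ref{B}). For the latter we show that the volume form is a K\"ahler differential away from $q=0$.

Part II verifies the criterion for the Floer algebra of a sequence of Lagrangian spheres. We compute no product in this algebra directly. Instead we let it act on the Floer cohomology of tori. A small torus at a vertex of $B$ detects a component of $Y_0$. A large torus over a maximal cell detects the completion of $\cY$ at a $0$-stratum, because positivity of intersections with $D$ confines its holomorphic polygons to the right monoid. Every leading coefficient is traced to a constant triangle and is therefore $\pm1$. This is why no prime is lost.

\paragraph{What is not proved.}
We do not identify $\cY$ with the canonical family of \cite{GS3}. The signs in its gluing data and the mirror map remain undetermined. We also prove nothing about wrapped categories. Clause (iv) uses the generation criterion quoted as (F3) in Section \ref{fukaya}, which rests on the preprints \cite{Gan,SheOC}. The other clauses do not.

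\part{Algebraic aspects}

\section{Background material}\label{background}

\subsection{Face rings and dual degenerations}
Write $\Lambda_\tau$ for the tangent lattice of $\tau$. For $d\ge1$, let $\check v_d$ be the set of germs at $v$ of functions
\[
p=d\varphi+\lambda,\qquad \lambda\text{ integral affine},\quad p\ge0,\quad p(v)=0 .
\]
These are the lattice points in the $d$th dilate of a polytope whose normal fan is the fan at $v$. The zero set of $p$ is a cell $\tau(p)$. The germs which vanish on $\tau$ form a face $\check\tau_d$, and this does not depend on the vertex $v\in\tau$. Let $\check B_d$ be the union of the $\check v_d$, glued along these faces. Put
\[
S_\tau=\Z\oplus\bigoplus_{d\ge1}\Z[\check\tau_d],\qquad Y_\tau=\Proj S_\tau .
\]
We write $z^p$ for monomials, and $y_\sigma$ for $Y_\sigma\cong\Spec\Z$.

A \emph{face ring} is a graded subring $S\subset\prod_vS_v$ with $S_0=\Z$, such that $S_d$ has a basis $\theta_p$, $p\in\check B_d$, of the following form. The $v$-component of $\theta_p$ is $\pm z^p$ if $p\in\check v_d$, and is zero otherwise. Then $Y_0=\Proj S$ is the union of the $Y_v$. There is a resolution
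\[
0\to\cO_{Y_0}\to\bigoplus_v\cO_{Y_v}\to\bigoplus_e\cO_{Y_e}\to\cdots,
\]
whose $p$-th graded piece is the augmented cochain complex of $\tau(p)$. Hence $H^*(\cO)=H^*(B;\Z)$, and $H^*(\cO(d))=S_d$ for $d\ge1$. The face ring of a fan supported on the cone over a ball is Cohen--Macaulay, and over a sphere it is Gorenstein \cite{Sta}. Since $B$ is orientable, the logarithmic volume forms of the $Y_v$ trivialize the dualizing sheaf of $Y_0$.

Let $P_\sigma$ be the monoid of non-negative integral affine functions on $\sigma$. Its completed algebra $\Z[[P_\sigma]]$ is a $\Z[[q]]$-algebra, with $q=z^1$. Restriction to $\sigma$ maps $\check v_d$ into $P_\sigma$ for $v\in\sigma$. Every element of $P_\sigma$ which vanishes at $v$ arises in this way for large $d$.

\begin{defn}
A \emph{dual degeneration} is a flat projective $\Z[[q]]$-scheme $\cY$ whose central fibre is $\Proj$ of a face ring, with the following property. For each $\sigma$, the completion of $\cO_\cY$ along $y_\sigma$ is isomorphic to $\Z[[P_\sigma]]$ over $\Z[[q]]$, in such a way that $Y_v$ is cut out by the $z^p$ with $p(v)>0$.
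\end{defn}

Over $\C[[q]]$ this is a toric degeneration with dual intersection complex $(B,\cP)$ in the sense of \cite{GS1}.

\subsection{Simple singularities}
For an edge $e$ from $v$ to $v'$, let $d_e$ be its primitive tangent vector. Going from $v$ to $v'$ through $\sigma$ and back through $\sigma'$ has monodromy $m\mapsto m+\langle n_e^{\sigma\sigma'},m\rangle d_e$. If $\sigma\cap\sigma'=\rho$ has codimension one, then $n_e^{\sigma\sigma'}$ is $\kappa_{e\rho}$ times a primitive conormal to $\rho$.

We take simplicity \cite[Definition 1.60]{GS1} to include positivity of the $\kappa_{e\rho}$. It provides the following data for each $\tau$ with $0<\dim\tau<n$.
\begin{itemize}
\item Disjoint sets $\Omega_i$ of edges of $\tau$, and disjoint sets $R_i$ of codimension one cells containing $\tau$. One has $\kappa_{e\rho}=1$ if $e\in\Omega_i$ and $\rho\in R_i$ for some $i$, and $\kappa_{e\rho}=0$ otherwise.
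\item Simplices $\Delta_i=\operatorname{conv}\{a_i(v):v\in\tau\}$. Here $a_i(v')-a_i(v)$ is $d_e$ for $e\in\Omega_i$, and is zero for other edges.
\item Simplices $\check\Delta_i=\operatorname{conv}\{n_e^{\sigma\sigma'}:\sigma'\supset\tau\}$, where $\sigma\supset\tau$ is fixed and $e$ is any edge in $\Omega_i$.
\end{itemize}
The singularities are \emph{standard} if, for each $\tau$, the edges issuing from one vertex of each $\Delta_i$ together form part of a lattice basis, and the same holds for the $\check\Delta_i$. These are the conditions under which the local models of \cite{GS2}, on both sides of the mirror, have smooth rather than orbifold general fibres.

\section{Recognizing a dual degeneration}

A \emph{directed algebra} consists of modules $A_{jk}$, for integers $j\le k$, with associative products $A_{jk}\otimes A_{kl}\to A_{jl}$, where $A_{jj}$ is the ground ring. A graded ring $S$ gives one, with $A_{jk}=S_{k-j}$.

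\begin{prop}\label{face}
Let $\bar A$ be a directed algebra over $\Z$, with $\bar A_{jk}$ free of rank $|\check B_{k-j}|$ for $j<k$. Suppose given multiplicative surjections $r_v\colon\bar A_{jk}\to\Z[\check v_{k-j}]$ such that:
\begin{enumerate}
\item[(a)] $\bigoplus_vr_v$ is injective after tensoring with any field;
\item[(b)] the kernel $I_\tau$ of $\bar A_{jk}\to\Z[\check v_{k-j}]\to\Z[\check\tau_{k-j}]$ is the same for all $v\in\tau$.
\end{enumerate}
Then, after changing the $r_v$ by signs, they identify $\bar A$ with the directed algebra of a face ring.
\end{prop}

\begin{proof}
For $v,v'\in\tau$, the two descriptions of $\bar A/I_\tau$ differ by an automorphism $g$ of the directed algebra of $S_\tau$. By (b), $g$ preserves the ideal of every toric stratum. The rule $s/s'\mapsto g(s)/g(s')$ defines an automorphism of $Y_\tau\otimes\Q$ which preserves every stratum, and such an automorphism is a translation. So $g$ multiplies each monomial by a scalar, which must be $\pm1$.

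The scalars in bidegrees $(j,j+1)$ and $(0,1)$ differ by an overall sign $\epsilon^j_{vv'}$. This sign does not change when $\tau$ is enlarged, and it defines a $1$-cocycle on $B$. Since $H^1(B;\pm1)=0$, we can absorb it into the $r_v$. Now the maps $g$ depend only on $k-j$, and the tuples compatible with them form a graded ring. Its degree $d$ part is a sum, over $p\in\check B_d$, of groups of rank at most one. By (a) and the rank hypothesis, all these groups have rank one and $\bar A_{j,j+d}$ is their sum.
\end{proof}

Given a face ring $S$, fix $k_0$ with two properties. The Veronese ring $S^{(k_0)}$ is generated in degree one, with quadratic relations. Every indecomposable element of $P_\sigma$ which vanishes at a vertex $v$ comes from $\check v_{k_0}$. Let $\fm$ denote the augmentation ideal of a completed monoid algebra.

\begin{prop}\label{recognize}
Let $A$ be a directed algebra of finite free $\Z[[q]]$-modules which reduces modulo $q$ to that of $S$. Suppose given multiplicative linear maps $r_\sigma\colon A_{jk}\to\Z[[P_\sigma]]$ such that:
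\begin{enumerate}
\item[(a)] modulo $\fm$, the map $r_\sigma$ is evaluation at $y_\sigma$, up to sign;
\item[(b)] if $p\in P_\sigma$ is indecomposable and vanishes at a vertex, and $s\in A_{0,k_0}$ lifts $\theta_p$, then $r_\sigma(s)\equiv\pm z^p$ modulo $(q)+\fm^2$.
\end{enumerate}
Then there is a dual degeneration $\cY$, with an ample bundle $\cO(1)$, and there are multiplicative isomorphisms $A_{k_0j,k_0k}\cong H^0(\cY,\cO(k-j))$.
\end{prop}

\begin{proof}
We use the point schemes of Artin--Tate--Van den Bergh \cite{ATV}. Reindex so that $k_0=1$. For a finite interval $J\supset[0,2]$, let
\[
\cY_J\subset\prod_{[j,j+1]\subset J}\PP(A_{j,j+1})
\]
be cut out by the kernels of the maps $A_{j,j+1}\otimes\dots\otimes A_{k-1,k}\to A_{jk}$. These are surjections of free modules, so the construction commutes with setting $q=0$. There the commutators and the quadrics cut out a diagonal copy of $Y_0$.

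By (a), $r_\sigma$ gives a homomorphism from the completion of $\cO_{\cY_J}$ along $y_\sigma$ to $\Z[[P_\sigma]]$. By (b) it is surjective. Modulo $q$ and any power of the augmentation ideal, both rings are free over $\Z$ on the same set of monomials. So the map is bijective modulo $q$. Its target has no $q$-torsion, so it is bijective. The branches $Y_v$ have distinct cotangent spaces, and hence correspond correctly by (b).

The ideal of $q$-power torsion in $\cO_{\cY_J}$ now vanishes at the generic points of $Y_0$. As $Y_0$ is reduced, this ideal lies in $(q)$. It therefore equals $q$ times itself, and is zero. Thus $\cY_J$ is flat. The projections between the $\cY_J$ are isomorphisms modulo $q$, and hence are isomorphisms. The tautological line bundles agree on $Y_0$, so they are isomorphic, because $H^1(\cO_{Y_0})=0$. Finally, $A_{jk}\to H^0(\cO(k-j))$ is bijective modulo $q$, and hence bijective.
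\end{proof}

\section{Good reduction}

\begin{main}\label{B}
If the singularities of $B$ are simple and standard, then every dual degeneration is smooth over $\Z((q))$.
\end{main}

The functions constructed below imitate the coordinates on the local models of \cite{GS2}. That paper works in characteristic zero, and we do not use its results.

The scheme $\cY$ is Gorenstein. Since $H^1(\cO_{Y_0})=0$, its relative dualizing sheaf has a generator $\Omega$. Let $\Sigma$ be the closure of the non-smooth locus of $\cY[q^{-1}]$. It misses the sections $y_\sigma$ and the smooth locus of $Y_0$. So it meets each closed fibre in dimension at most $n-2$, and by semicontinuity it meets every fibre in dimension at most $n-2$. Thus $\cY$ is normal, and so are its geometric fibres over $\Z((q))$.

\subsection{Slab functions}
Fix $\sigma$. For an integral affine function $\lambda$ on $\sigma$, let $x_\lambda$ be the corresponding monomial in the completion at $y_\sigma$, with $q$ inverted. Let $m$ be the slope of $\lambda$. The restriction of $q^{-\lambda(v)}x_\lambda$ to $Y_v$ has the same divisor as the character $z^m$. So it equals $\xi_v(m)z^m$ for a unit $\xi_v(m)$. Change the characters by signs so that $\xi_v(m)=1$ on $y_\sigma$. The characters of different components then agree wherever both restrict to a common stratum.

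Let $e\subset\sigma$ run from $v$ to $v'$, with length $l$, and take $m$ with $\langle m,d_e\rangle=1$. Along the open torus of $Y_e$, the central fibre is a node times a torus. So \'etale locally $\cY$ has an equation $xy=g$. Here $x$ and $y$ lift $z^m$ on $Y_v$ and $z^{-m}$ on $Y_{v'}$, and $g$ is a function of $q$ and lifted torus coordinates. The leading term of $g$ in $q$ is independent of the lifts. Comparing with $x_\lambda x_{l-\lambda}=q^l$, we find
\begin{equation}\label{slab}
xy=q^l\bigl(f_e+O(q)\bigr),\qquad f_e^{\langle m,d_e\rangle}=\xi_{v'}(m)/\xi_v(m)\quad\text{on }Y_e .
\end{equation}
The second identity holds for all $m$. The function $f_e$ is a Laurent polynomial over $\Z$, regular at $y_\sigma$ with value $1$.

\begin{lem}\label{slabs}
Let $\tau\subset\sigma$, with $0<\dim\tau<n$, and let $e$ be an edge of $\tau$. If $e$ lies in no $\Omega_i$, then $f_e|_{Y_\tau}=1$. If $e\in\Omega_i$, then $F_i=f_e|_{Y_\tau}$ depends only on $i$. The $F_i$ are part of a system of \'etale coordinates over $\Z$ on the open torus of $Y_\tau$. On the affine chart of $Y_0$ at $y_\sigma$ there is a function $\tilde F_i$ which restricts to $f_e$ on $Y_e$ for every $e\in\Omega_i$.
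\end{lem}

\begin{proof}
Replacing $\sigma$ by $\sigma'\supset\tau$ changes the transport of $m$ from $v$ to $v'$. It therefore multiplies $f_e$ by a signed monomial with exponent $\pm n_e^{\sigma\sigma'}$. The result is regular at $y_{\sigma'}$ with value $1$, and the $y_{\sigma'}$ are all the torus-fixed points of $Y_\tau$. So the Newton polytope of $f_e|_{Y_\tau}$ is a point if $e$ lies in no $\Omega_i$, and is $\pm\check\Delta_i$ if $e\in\Omega_i$. Its vertex coefficients are $\pm1$. In the second case $f_e|_{Y_\tau}$ has the form $1\pm z_1\pm\dots\pm z_c$ in suitable torus coordinates, with disjoint sets of variables for different $i$. In particular it is irreducible.

Suppose that $F$ occurs as $f_e|_{Y_\tau}$ for some $e\in\Omega_i$. By \eqref{slab}, the order of $\xi_v/\xi_{v_0}$ along $F=0$ is a vector $a_F(v)\in\Lambda_\tau$, where $v_0$ is a base vertex. Along an edge $e$ it increases by $d_e$ if $f_e|_{Y_\tau}=F$, and is constant otherwise. So $\Delta_i$ is the Minkowski sum of the lattice polytopes $\operatorname{conv}\{a_F(v)\}$, up to translation. A standard simplex has no nontrivial decomposition of this kind. Hence only one $F$ occurs.

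Two edges $e,e'\in\Omega_i$ have $\kappa_{e\rho}=\kappa_{e'\rho}=1$ for some $\rho$. So they also lie in the same class for the smallest cell $\tau'$ containing both. By what we have just proved, $f_e=f_{e'}$ on $Y_e\cap Y_{e'}=Y_{\tau'}$. Functions on a union of toric strata glue, monomial by monomial, and this gives $\tilde F_i$.
\end{proof}

\subsection{Lifting leading terms}
Let $y$ be a closed point in the open torus of $Y_\tau$, and let $O=\cO_{\cY,y}$. From now on we keep only the indices $i$ with $F_i(y)=0$. Thus $f_e$ is a unit at $y$ unless $e$ lies in one of the remaining $\Omega_i$.

For $\lambda$ of slope $m$, put
\[
I=\{G\in O[q^{-1}]:\ord_{Y_v}G\ge\lambda(v)\text{ for all }v\in\tau\}.
\]
The \emph{leading terms} of $G\in I$ are the functions $g_v=z^{-m}(q^{-\lambda(v)}G)|_{Y_v}$.

\begin{lem}\label{lift}
If $m$ is constant on every $\Delta_i$, then $I$ has a generator whose leading terms are units. Suppose instead that $m$ is constant on all of them except $\Delta_i$, where it differs by a constant from the indicator function of a vertex $a$. Then some $G\in I$ has $g_v=\tilde F_i\cdot(\text{unit})$ when $a_i(v)=a$, and $g_v$ a unit otherwise.
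\end{lem}

\begin{proof}
In the second case put $\epsilon(v)=1$ if $a_i(v)=a$, and $\epsilon(v)=0$ otherwise. In the first case put $\epsilon=0$. Define
\[
N=\Bigl\{(g_v)\in\bigoplus_{v\in\tau}\cO_{Y_v,y}:\ g_{v'}=f_e^{\langle m,d_e\rangle}g_v\text{ on }Y_e\text{ for each edge }e\Bigr\}.
\]

\emph{Step 1: $N$ is Cohen--Macaulay.} The functions
$u_e=f_e^{\langle m,d_e\rangle}\tilde F_i^{\,\epsilon(v)-\epsilon(v')}$
are units on $Y_e$ at $y$. By \eqref{slab}, their product around a closed path in a face $\tau'$ is $1$ on $Y_{\tau'}$. So they define a cocycle of units $u_{vv'}$ on the intersections $Y_v\cap Y_{v'}$. This cocycle is a coboundary. To see this, choose units on the $Y_v$ one at a time. At each stage the required values on a union of strata of $Y_v$ are compatible, so they glue, and a unit on a closed subscheme of a local scheme extends.

After rescaling by these units, $N$ is defined by $g_{v'}=\tilde F_i^{\,\epsilon(v')-\epsilon(v)}g_v$. In the first case $N\cong O/q$. In the second, let $Y^c$ be the union of the $Y_v$ with $\epsilon(v)=c$. Transversally to $Y_\tau$, the central fibre is given by the face ring of the normal fan of $\tau$. The subscheme $Y^1$ corresponds to the normal cone of $\Delta_i$ at $a$, and $Y^0$ to the closure of its complement. These are cones over balls, and their intersection is a cone over a sphere. So $Y^0$, $Y^1$ and $Y^0\cap Y^1$ are Cohen--Macaulay. The exact sequence
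\[
0\to N\to\cO_{Y^0}\oplus\cO_{Y^1}\xrightarrow{(\tilde F_i,\,-1)}\cO_{Y^0\cap Y^1}\to0
\]
shows that $N$ is Cohen--Macaulay too. It contains $(1,\tilde F_i)$.

\emph{Step 2: leading terms identify $I/qI$ with $N$ in codimension two.} Over the smooth locus of $Y_0$ this is clear. On the open torus of $Y_e$ we use \eqref{slab}. If $f_e$ is a unit or $\langle m,d_e\rangle=0$, then $I$ is generated by a monomial in $x$ and $q$. Otherwise we may assume that $\langle m,d_e\rangle=1$ and $\lambda(v)=0$. Then $I=(x,q^l)$. The leading terms of these generators are $(1,f_e)$ and $(0,y)$, and they generate $N$. The only other points of codimension at most two in $Y_0$ are generic points of strata. They specialize to $y_\sigma$, where $x_\lambda$ generates $I$ and has unit leading terms. Since the $Y_v$ are normal, we get an injection $I/qI\to N$ whose cokernel $Q$ is supported in codimension at least three.

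\emph{Step 3: $Q=0$.} If not, localize at a generic point $\mathfrak p$ of its support. By Step 1, $H^1_{\mathfrak p}(I/qI)=Q$ and $H^2_{\mathfrak p}(I/qI)=0$. The module $I$ is reflexive, over a local ring of dimension at least four. So $H^1_{\mathfrak p}(I)=0$, and $H^2_{\mathfrak p}(I)$ is finitely generated by Grothendieck's finiteness theorem \cite[VIII]{SGA2}. Multiplication by $q$ on $H^2_{\mathfrak p}(I)$ is surjective, with kernel $Q$. By Nakayama's lemma $Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We claim that $\Omega$ is locally the image of a K\"ahler $n$-form on $\cY[q^{-1}]$. Every point specializes to a closed point $y\in Y_0$. Since $\Sigma$ misses the $y_\sigma$ and the smooth locus, we may assume that $y$ is as above.

Fix $v\in\tau$, and translate so that $a_i(v)=0$. Extend the nonzero vertices $a$ of the $\Delta_i$ to a basis of $\Lambda_\tau$. Let $m_{i,a}$ and $m'_j$ be covectors on $\sigma$ which restrict to the dual basis, and put $m_{i,0}=-\sum_{a\ne0}m_{i,a}$. Apply Lemma \ref{lift} to these slopes, with $\lambda(v)=0$. We obtain elements $G_{i,a}$ and units $G'_j$ of $O[q^{-1}]$. The product $t_i=\prod_aG_{i,a}$ lies in $O$, and restricts to $\tilde F_i\cdot(\text{unit})$ on $Y_v$. By Lemma \ref{slabs} there are $b_k\in O$ which, with the $t_i$, give \'etale coordinates on $Y_\tau$ at $y$. Consider the relative $n$-form
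\begin{align*}
\vartheta&=\bigwedge_{i,a}dG_{i,a}\wedge\bigwedge_j\dlog G'_j\wedge\bigwedge_kdb_k\\
&=\pm\bigwedge_{i,\,a\ne0}\dlog G_{i,a}\wedge\bigwedge_idt_i\wedge\bigwedge_j\dlog G'_j\wedge\bigwedge_kdb_k .
\end{align*}
The first expression shows that $\vartheta$ is a K\"ahler form over $O[q^{-1}]$. The second shows that it is regular at the generic points of $Y_0$. By normality, $\vartheta/\Omega\in O$.

On $Y_v$, the logarithmic factors in the second expression have residues along $Y_\tau$ which form a basis of $\Lambda_\tau^*$. The other factors form a basis of the cotangent space of $Y_\tau$ at $y$. So $\vartheta$ generates the logarithmic canonical bundle of $Y_v$ at $y$, as $\Omega$ does. Thus $\vartheta/\Omega$ is a unit, and the claim follows.

Now take a closed point of a geometric fibre over $\Z((q))$. By the claim, a generic linear projection from an affine neighbourhood to $\mathbb A^n$ is quasi-finite and pulls back the volume form to a generator of the dualizing sheaf. It is therefore \'etale in codimension one near the point. The fibre is normal, so the projection is \'etale there, by purity of the branch locus.
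\end{proof}

\part{Symplectic geometry and the mirror}

\section{Lagrangians in a positive degeneration}

Normalize $\omega$ to represent $c_1(\cO(1))$, and put $\mu_m=|w_m|^2/\sum|w_{m'}|^2$. For a function $f$ on the lattice points, write $f(\mu)=\sum\mu_mf(m)$.

\subsection{Tori and the positive locus}
The toric charts give Thom's condition near $B$: if $x_i\in X_{t_i}$ converges to $x\in X_0$, then every tangent vector to the stratum through $x$ is a limit of vectors tangent to $X_{t_i}$ at $x_i$. It has the following consequence.
\begin{itemize}
\item[(T)] If a continuous vector field is tangent to the strata along $X_0$, then its component $\omega$-orthogonal to $X_t$ tends to zero with $t$, uniformly near $B$.
\end{itemize}
Let $E$ be the horizontal lift of the rotation of the $t$-plane with period one, viewed as a vector field in $\PP^N$. Applying (T) to toric lifts of the rotation shows that $E\to0$ near $B$.

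\begin{lem}
There is a real family of symplectic submanifolds $X'_t\subset\PP^N$, with $X'_0=X_0$, which satisfies Thom's condition and is a monomial image of $V_v$ near each vertex. For $t>0$ there are real symplectomorphisms $X'_t\to X_t$ whose displacement tends to zero with $t$.
\end{lem}

\begin{proof}
In the chart at $v$ we have $w_m/w_v=h_mz^m+tg_m$. Here $z^m$ is the monomial $(m-v,\varphi_v(m))$ if $m$ lies in the star of $v$, and is zero otherwise. The function $h_m$ is a unit with $h_m(0)>0$, as one sees by comparing divisors on the components of $X_0$.

Embed $V_v$ by the coordinates $\zeta_m=h_m(0)z^m$. Let $\chi$ vanish near $0$ and equal $1$ outside a ball of radius $r_0$, with $|d\chi|=O(1/r_0)$. Define $X'_t$ in the chart as the image of the fibre of $V_v$ under
\[
\zeta_m\mapsto(h_m/h_m(0))^\chi\zeta_m+\chi tg_m .
\]
For $|t|\ll r_0\ll1$ this ambient map is $C^1$-close to the identity, so $X'_t$ is symplectic. At $t=0$ it preserves every stratum, because $h_m$ is multiplicative in $m-v$ on each $X_\sigma$. Interpolate linearly from $\chi$ to $1$, and use symplectic parallel transport. Its velocity tends to zero by (T).
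\end{proof}

We construct Lagrangians in $X'_t$ and transfer them to $X_t$ without change of notation. Transport does not change the areas of polygons.

Near $v$ the compact torus acts on $X'_t$, with moment map $u=\sum\mu_mm$. Fix small disjoint convex neighbourhoods $U_v\subset B$ of the vertices. For small $t$, each $u\in U_v$ has a single orbit $T_u$ as its fibre. For $u$ in a compact subset of the interior of $\sigma$, define $T_u$ by transporting the moment fibre in $X_\sigma$ along the real $t$-axis. The two definitions agree where both apply. These tori have Maslov class zero. Conjugation preserves them and acts by $-1$ on $H^1$.

The non-negative loci in the charts, for $t\ge0$, form a topological manifold with boundary $B$. Its fibre over $t>0$ is a closed Lagrangian $L_0$. By the collar theorem $L_0$ is homotopy equivalent to $B$. Let $L_k$ be its image under the flow of $-E$ for time $k$. For fixed $k$, it approaches $B$ as $t\to0$.

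\subsection{The divisor}
For each cell $\tau_0$, order the lattice points of $B$. Put the vertices of $\tau_0$ first, then the other vertices, then the rest. Choose weights $c_m>0$ which decrease very fast in this order. Each should exceed the sum of the later ones. Also, the weighted barycentre of the lattice points of any cell should lie inside $U_v$, where $v$ is the first vertex of that cell. We call the order and the weights \emph{adapted} to $\tau_0$.

Let $m(v,\sigma)$ be the first point of $\sigma$ in the order adapted to $v$. Thus $m(v,\sigma)=v$ if $v\in\sigma$. Let $u_\sigma$ be the average of $m(v,\sigma)$ over all vertices $v$ of $B$. It lies in the interior of $\sigma$.

In the interior of each cell $\tau$ choose a compact convex body $C_\tau$, whose interior meets $U_v$ for every $v\in\tau$. We require the interior of $C_\sigma$ to contain $u_\sigma$ and the barycentre for the weights adapted to $\sigma$.

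Now put $s_v=\sum_mb_{v,m}w_m$, with $b_{v,v}=1$ and generic positive coefficients. These should decrease so fast, in the order adapted to $v$, that the term $m(v,\sigma)$ dominates over $C_\sigma$ for every $\sigma$. Let
\[
H_v=\{s_v=0\},\qquad D=\bigcup_vH_v,\qquad M=X\setminus D .
\]
For all small $t>0$ the $H_v$ are smooth and cross normally. They avoid a neighbourhood of $B$, and the tori over $C_\sigma$. Moreover $H_v$ avoids the tori over $U_v$.

Let $\alpha_v$ be the primitive of $\omega$ on $\PP^N\setminus H_v$ given by the trivialization $s_v$. We use the average of the $\alpha_v$ as Liouville form on $M$. For $u\in C_\sigma$, the periods of $\alpha_v$ on $T_u$ are $u-m(v,\sigma)$. So $T_\sigma:=T_{u_\sigma}$ is exact. The tori $T_v$ and the homotopy spheres $L_k$ are exact too.

\subsection{Moving the intersection points towards the vertices}

\begin{lem}\label{h}
For each cell $\tau_0$ there is a smooth function $h$ of $\mu$ with the following properties.
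\begin{enumerate}
\item[(a)] In the interior of each cell $\tau$ it has exactly one critical point $x_\tau$, as close as we like to the barycentre for the weights adapted to $\tau_0$.
\item[(b)] $h(x_\tau)>\max_{C_{\tau_0}}h$ whenever $\tau\not\supset\tau_0$.
\item[(c)] Near $x_\tau$ we have $h=Q(u)-\ell(\mu)$. Here $Q$ has positive definite Hessian and a critical point at $x_\tau$. The function $\ell\ge0$ differs from $\varphi$ by a real affine function, and vanishes exactly on $\tau$. It may be chosen generically.
\end{enumerate}
\end{lem}

\begin{proof}
Start from $h_\eta=-\sum c_m\log(\mu_m+\eta)$, with $\eta>0$ small. The interior of $\tau$ has coordinates $x$ in which $\mu_m$ is proportional to $e^{\langle m,x\rangle}$. On compact subsets,
\[
h_\eta-|\log\eta|\sum_{m\notin\tau}c_m\ \longrightarrow\ -\sum_{m\in\tau}c_m\log\mu_m\qquad(\eta\to0).
\]
The limit is the function of Birch's theorem in statistics. It is strictly convex in $x$, with its minimum over the weighted barycentre. The constant term gives (b), since a cell which does not contain $\tau_0$ misses one of its vertices.

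Let $\ell\ge0$ be affine on a cell and vanish exactly on a proper face. Translation in $x$ gives a vector field $\zeta$ with $\zeta\mu_m=\mu_m(\ell(m)-\ell)$. Where $\ell$ is small,
\begin{equation}\label{zeta}
c\,\ell\le\zeta\ell\le C\ell,\qquad\zeta u=O(\ell),\qquad
\zeta h_\eta=-\sum_m\frac{c_m\mu_m(\ell(m)-\ell)}{\mu_m+\eta}\le-\ell .
\end{equation}
The last inequality holds as soon as $\mu_m+\eta$ is below a fixed constant for all $m$ off the face. So there are no critical points near the boundary of a cell, and (a) holds.

To arrange (c), take affine coordinates $(u',u'')$ at $x_\tau$ in which $\tau=\{u''=0\}$. Put $Q=h_\eta(u',0)+|u''|^2$, and replace $h_\eta$ near $x_\tau$ by
\[
h=h_\eta+\chi\cdot(Q-\ell-h_\eta),\qquad\chi=\chi_1(u)\chi_2(\ell).
\]
This makes no change on $\tau$. On a larger cell, near $x_\tau$, both $\zeta h_\eta$ and $\zeta(Q-\ell)$ are at most $-c'\ell$ for some $c'>0$. Integrating along $\zeta$ shows that $Q-\ell-h_\eta=O(\ell)$. Choose the cutoff $\chi_2$ with small support and with $|\ell\chi_2'|$ small. Then $\zeta\chi$ is small by \eqref{zeta}. So $\zeta h<0$, and no critical point has been created.
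\end{proof}

Let $\ell_t$ be the convolution of $\ell$ with a mollifier of width $t$. The restriction of $\ell_t(u)-\ell(\mu)$ to $X'_t$ tends to zero in $C^1$. Indeed, the Hamiltonian field of $\ell_t(u)$ is rotation by $d\ell_t(u)$. That of $\ell(\mu)$ differs by $E$ from the ambient rotation with weights $\ell(m)$. At a point of a stratum $X_{\tau'}$, both converge to rotation by $d\ell|_{\tau'}$. Put
\[
H=\delta h+(1-\delta)\sum_\tau\chi\cdot\bigl(\ell_t(u)-\ell(\mu)\bigr),
\]
where each summand uses the $\chi$ and $\ell$ chosen at $x_\tau$. Let $L_k^h$ be the image of $L_0$ under the flow of $-E+X_H$ for time $k$, where $X_H$ is the fibrewise Hamiltonian field.

\begin{prop}\label{sections}
Fix $h$ and a finite range of indices. Choose $\delta$ small, and then $t$ small.
\begin{enumerate}
\item[(a)] $L^h_k$ is Lagrangian isotopic to $L_k$ inside a small neighbourhood of $B$. It meets each $T_u$, for $u\in U_v$ or $u\in C_\sigma$, transversely in one point.
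\item[(b)] Let $d=k-j>0$. Then $L^h_j$ and $L^h_k$ are transverse, and their intersection points tend to the $x_\tau$ as $t\to0$. Those near $x_\tau$ correspond to the $p\in\check B_d$ with $\tau(p)=\tau$.
\item[(c)] For suitable gradings, all these intersection points have degree zero.
\end{enumerate}
\end{prop}

\begin{proof}
Near $B$ the vector field is $\delta X_h+o(1)$, and $X_h$ is bounded. Over $C_\sigma$ its flow converges smoothly to a rotation of the moment fibres. Over $U_v$ its time-one map is the Hamiltonian flow of $\Psi=\varphi(\mu)+H$, which is a function of $u$. This proves (a), and shows that $L^h_k$ is the graph of $k\,d\Psi$ over $U_v$.

Let $x\ne x_\tau$ lie in the interior of $\tau$, and choose $Z\in T_x\tau$ with $dh(Z)\ne0$. There is a function $g$ which vanishes on $\R\PP^N$ and has $dg_x=\omega(\cdot,Z)$. By Thom's condition, $dg(X_h)$ has constant sign and is bounded away from zero near $x$, for all small $t$. So $g$ is strictly monotone along short trajectories starting near $x$, and they cannot return to $L_0$. By compactness, the intersection points accumulate only at the $x_\tau$.

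Near $x_\tau$ we have $\Psi=(1-\delta)\ell_t+\delta Q+(\text{affine})$, which has positive definite Hessian. The intersection points are the critical points of the functions $d\cdot\Psi+\lambda$, with $\lambda$ integral affine. So they are nondegenerate minima, at most one for each slope. As $t\to0$, this function converges to $p+d\delta(Q-\ell)$, where $p=d\varphi+\lambda$. For small $\delta$, the limit has its minimum at $x_\tau$ exactly when $p$ is constant on $\tau$ and larger off $\tau$. This proves (b).

Grade the tori by their intersection with $L_0$, and then grade $L^h_k$ by its intersection with the tori. This is consistent, since the union of the $U_v$ and the $C_\sigma$ is connected. The degree of a point of $L^h_j\cap L^h_k$ is then its Morse index, which is zero. (With the opposite convention for Floer complexes, reverse the numbering of the $L_k$.)
\end{proof}

\subsection{Areas of triangles}
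Let $\beta$ be a triangle with sides on $L^h_j$, $L^h_k$ and $T_u$. Suppose first that $u\in C_\sigma$. The ratios $s_v/s_{v'}$ have positive real part near $B$, so only the side on $T_u$ contributes to their winding. Hence there is an integral affine function $p_\beta$ on $\sigma$, with slope given by the class of that side, such that
\begin{equation}\label{intersect}
\beta\cdot H_v=p_\beta(m(v,\sigma))\qquad\text{for all }v .
\end{equation}
We call $p_\beta$ the \emph{class} of $\beta$. The same definition applies to discs and to other polygons with such boundaries. If $\beta$ is holomorphic, for data which make all the $H_v$ holomorphic, then \eqref{intersect} at the vertices of $\sigma$ gives
\[
p_\beta\in P_\sigma .
\]
For $u\in U_v$ we define the class in the same way after sliding $u$ into each adjacent maximal cell, normalizing it by $p_\beta(v)=\beta\cdot H_v$. Since $L^h_k$ is the graph of $k\,d\Psi$, the result has the form $d\varphi+\lambda$ on $U_v$.

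\begin{lem}\label{area}
Suppose that the corner of $\beta$ on $L^h_j\cap L^h_k$ is near $x_\tau$. Then
\[
\omega(\beta)=p_\beta(u)+d\delta\bigl(h(u)-h(x_\tau)\bigr)+o(1)
\]
as $t\to0$, uniformly in $\beta$ and $u$.
\end{lem}

\begin{proof}
Flow the sides on $L^h_j$ and $L^h_k$ back to $L_0$, and attach the strips swept out in $\PP^N$. The area of each strip is the difference between the integrals of $H$ along its two bounding trajectories. Together the strips contribute $d\delta(h(x_\tau)-h(u))+o(1)$.

The enlarged surface is bounded by arcs in $\R\PP^N$, an arc of length $o(1)$ near $x_\tau$, and a loop over $u$. The form $\alpha_v$ vanishes on the real arcs. Its integral over the loop tends to $p_\beta(u)-p_\beta(v)$, where $v$ is a vertex with $u\in U_v$ or $v\in\sigma$. Stokes's theorem adds $\beta\cdot H_v=p_\beta(v)$. The error is independent of $\beta$ once its corners are fixed, because changing the class alters both sides equally.
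\end{proof}

\section{Fukaya categories}\label{fukaya}

\paragraph{The exact category.}
The Liouville completion of $M$ is independent of small $t>0$ \cite[\S4]{SeiB}. So $L_k$, $T_v$ and $T_\sigma$ define objects of one exact Fukaya category $\cF(M)$ over $\Z$ \cite{Sei}, for all $k\in\Z$. Any statement about finitely many of them may be checked using the $L^h_k$, with whichever $h$, $\delta$ and $t$ are convenient. By Proposition \ref{sections},
\[
\bar A_{jk}=HF^*(L_j,L_k)\qquad(j<k)
\]
lies in degree zero and is free of rank $|\check B_{k-j}|$.

\paragraph{The relative category.}
We use the following facts.
\begin{itemize}
\item[(F1)] \cite{PS} There is a curved deformation of $\cF(M)$ over $R$, in which a polygon $\beta$ has weight $\prod q_v^{\beta\cdot H_v}$. Polygons solve Floer's equation for almost complex structures which make every $H_v$ holomorphic. The Hamiltonian terms are supported away from $D$ and may be taken small. The data depend on the domain, marked by the preimage of $D$.
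\item[(F2)] Let conjugation $c$ preserve $D$, a brane $T$, and its spin structure. Then the curved algebra of $T$ is filtered quasi-isomorphic to its opposite, by a map which induces $c^*$ on $H^*(T)$ modulo $\fm$.
\item[(F3)] \cite{Gan,SheOC} Over any field $R\to\F$, a nonzero homologically smooth full subcategory of $\cF(X,D)\otimes\F$ split-generates.
\end{itemize}
Fact (F2) holds because conjugate perturbation data define the opposite algebra, and the algebra is independent of the data. For the signs see \cite[Appendix B]{SheV} and \cite{Sol}. Marked points on $D$ contribute no sign, since $c$ reverses both the orientation of the domain and the co-orientation of $D$. Fact (F3) is automatic generation, for a connected $X$ with $\Z$-graded quantum cohomology.

All our Floer groups in $M$ are free, so we may pass to a filtered minimal model. There $L_k$ has no curvature, since $H^2(L_k)=0$.

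The ratios $s_v/s_{v'}$ define a covering of $M$ with group $\Gamma=\Z^r/\Z(1,\dots,1)$. The $L_k$ lift to it. The operations are then homogeneous for a $\Gamma$-grading in which $q_v$ has degree the $v$th basis vector. The Floer groups of the $L_k$ have $\Gamma$-degree zero, because the covering is trivial near $B$. So their structure constants lie in $\Z[[q]]$. In particular we obtain a directed algebra $A$ over $\Z[[q]]$ which deforms $\bar A$.

When $T_\sigma$ is included, the same argument applies with the quotient of $\Gamma$ by the image of $H_1(T_\sigma)$. The structure constants then lie in the subring
\[
\Z[[P_\sigma]]\subset R,\qquad z^p=\prod_vq_v^{p(m(v,\sigma))} .
\]

\begin{lem}\label{unobstructed}
In the minimal model, $T_\sigma$ has no curvature.
\end{lem}

\begin{proof}
This is Solomon's argument \cite{Sol}. Let $o(b)=\sum\mu^k(b,\dots,b)$, a formal series in $b\in H^1(T_\sigma)$ with values in $H^2(T_\sigma)\otimes R$. For the opposite algebra the corresponding series is $-o(-b)$. Conjugation acts by $-1$ on $H^1$ and by $+1$ on $H^2$. So (F2) gives
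\[
-o(b+\cdots)=(1+\cdots)\,o(b),
\]
where the omitted terms lie in $\fm$ or have higher order in $b$. Take the lowest term of $o$, first in the $\fm$-adic order and then in $b$. It equals its own negative. Since $R$ is torsion-free, $o=0$.
\end{proof}

Each $\hom(L_k,T_\sigma)$ has rank one. So composition gives multiplicative maps
\[
r_\sigma\colon A_{jk}\to\Z[[P_\sigma]] .
\]

\section{The mirror at $q=0$}

Give $T_v$ its universal rank one local system. Composition in $\cF(M)$ defines multiplicative maps
\[
r_v(y)=\sum_\beta\pm z^{p_\beta},\qquad p_\beta(v)=0,
\]
on $\bar A$. The finite sum is over triangles in $M$ with a corner at $y$ and a side on $T_v$.

\subsection{Moving the torus}
We compare $T_v$ with the non-exact tori $T_u$, $u\in U_v$, counting only curves disjoint from $H_v$. These tori lie in a small polydisc $K_v=\{|w_m/s_v|\le r_1,\ m\ne v\}$. Use tame almost complex structures which make $H_v$ holomorphic. Along the boundary on the torus, require them to be standard outside $K_v$.

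No bubbling occurs. Spheres, and discs on $L^h_k$, would meet $H_v$. A disc on $T_u$ stays in $K_v$ by the maximum principle. There $X$ is an open subset of $(\C^*)^n$, so the boundary of the disc is contractible in $T_u$, and its area is zero.

Classical Floer theory, with no Hamiltonian terms, therefore defines series $r_u(y)=\sum\pm z^{p_\beta}$ with integer coefficients and $p_\beta(u)\to\infty$. A change of auxiliary data multiplies $r_u$ by a series $\pm1+\sum_{\lambda(u)>0}n_\lambda z^\lambda$. For $u=v$ we recover $r_v$, because a curve with boundary near $B$ has the same intersection number with every component of $D$.

Let $\nu_u$ of a series be the least value of $p(u)$ among its terms. Call $u$ \emph{general} if the segment $[v,u]$ avoids the image of $L^h_j\cap L^h_k$. Such points are dense, since $v$ is not in this finite set when $\ell$ is generic.

\begin{lem}\label{flux}
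Let $u$ be general, and let $s,s'\in\bar A_{jk}$, with coefficients in $\Z$ or in a field. Then:
\begin{enumerate}
\item[(a)] $r_u(s)=0$ if and only if $r_v(s)=0$;
\item[(b)] $r_u(s)\,r_v(s')=r_u(s')\,r_v(s)$;
\item[(c)] $\nu_u(r_v(s))\ge\nu_u(r_u(s))$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Fukaya's trick \cite{Fuk,Abo}. Take $u_0$ on the segment and $u_1$ close to it. There is a $C^1$-small isotopy, supported in $K_v$, which preserves $L^h_j$ and $L^h_k$ and moves $T_{u_0}$ to $T_{u_1}$. It takes tame data to tame data. So one series computes both $r_{u_0}(s)$ and $r_{u_1}(s)$.

Statements (a) and (b) are insensitive to the auxiliary data. Hence they are locally constant along the segment, and they hold at $v$. Likewise $u_1\mapsto\nu_{u_1}(r_{u_1}(s))$ is well defined on the segment, and is locally a minimum of affine functions. So it is concave. Near $v$ it agrees with the linear function $\nu_{u_1}(r_v(s))$, and (c) follows.
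\end{proof}

\subsection{The central fibre}

\begin{prop}\label{central}
The maps $r_v$ satisfy the hypotheses of Proposition \ref{face}. If $h$ is adapted to $\tau_0$, then $I_{\tau_0}$ is spanned by the intersection points near the $x_\tau$ with $\tau\not\supset\tau_0$.
\end{prop}

\begin{proof}
Let $y$ be an intersection point near $x_\tau$. Holomorphic triangles have non-negative area. By Lemmas \ref{area} and \ref{flux}(c), and continuity, every monomial $z^p$ in $r_v(y)$ satisfies
\begin{equation}\label{bound}
p(u)\ge d\delta\bigl(h(x_\tau)-h(u)\bigr)-o(1)\qquad(u\in U_v).
\end{equation}
The slopes of $p$ along the edges at $v$ are integers. For small $\delta$ they are therefore non-negative, so $p\in\check v_d$.

\emph{Injectivity.} Let $s\ne0$ have coefficients in a field. Since $L^h_j$ and $L^h_k$ are exact, the area of a triangle of a given class depends on its corner only through an action term. Choose the point $y$ in the support of $s$ for which this area is largest. It lies over some $U_v$.

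Take a general $u$ near the image of $y$. Move $T_u$ by a small Hamiltonian isotopy so that it passes through $y$. This multiplies $r_u$ by a unit. The constant triangle at $y$ has index zero and no infinitesimal deformations, so it is regular. Any other triangle in its class, with corner in the support of $s$, would be nonconstant and have area at most zero. So $r_u(s)\ne0$, and $r_v(s)\ne0$ by Lemma \ref{flux}(a).

\emph{Surjectivity.} Take $h$ adapted to $v$. The intersection points over $U_v$ are those near the $x_\tau$ with $v\in\tau$, and there are $|\check v_d|$ of them. We have just shown that $r_v$ is injective on their span over every field. So it maps that span isomorphically to $\Z[\check v_d]$.

\emph{Faces.} Take $h$ adapted to $\tau_0$, and let $F$ be the span described in the statement. It is a direct summand of corank $|(\check\tau_0)_d|$. For any $v\in\tau_0$, apply \eqref{bound} at a point $u\in C_{\tau_0}\cap U_v$. By Lemma \ref{h}(b), every monomial of $r_v(F)$ has $p(u)>0$. So $F$ lies in the kernel of the surjection to $\Z[(\check\tau_0)_d]$ defined by $v$. By rank, it is that kernel.
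\end{proof}

Thus $\bar A$ is the directed algebra of a face ring $S$. Put $Y_0=\Proj S$. To an object $T$ of $\cF(M)$, associate the graded $A_\infty$-module $\bigoplus_{d\ge0}\hom(L_{-d},T)$ over $S$, and then its complex of sheaves on $Y_0$. This defines an $A_\infty$-functor $\psi_0$, with $\psi_0(L_k)=\cO(k)$. The next result plays the part of Polishchuk's theorem \cite{Pol}.

\begin{prop}\label{ff}
The functor $\psi_0$ is fully faithful on the $L_k$.
\end{prop}

\begin{proof}
It is bijective on $HF^0(L_j,L_k)$ for $j\le k$. The remaining groups lie in degree $n$. They are dual to these, by Poincar\'e duality on one side and Serre duality on the other. So it suffices to show that $HF^n(L_j,L_j)\to H^n(\cO)$ is nonzero over every field.

By Proposition \ref{central}, $\psi_0$ sends $T_v$ with its rank one local systems to the skyscrapers at the points of the open torus of $Y_v$. Take the trivial local system, with image $\cO_y$. Varying it to first order shows that $HF^1(T_v,T_v)$ maps onto $\mathrm{Ext}^1(\cO_y,\cO_y)$. This group generates the Ext algebra, so $\psi_0$ is nonzero on $HF^n(T_v,T_v)$.

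Let $f$ and $f'$ generate $HF^0(L_j,T_v)$ and $HF^n(T_v,L_j)$. Then $ff'$ generates $HF^n(T_v,T_v)$, so $\psi_0(f)$ and $\psi_0(f')$ are nonzero. By Serre duality, $\psi_0(f'f)\ne0$.
\end{proof}

\section{Identifying the mirror over $\Z[[q]]$}

Choose $k_0$ for $S$ as before Proposition \ref{recognize}. Fix $t$ so small that the constructions above apply to the indices $0$ and $k_0$, with $h$ adapted to each maximal cell.

\begin{prop}\label{chart}
The maps $r_\sigma$ satisfy the hypotheses of Proposition \ref{recognize}.
\end{prop}

\begin{proof}
Use the $L^h_k$, with $h$ adapted to $\sigma$. Their isomorphisms with the $L_k$ lift to the relative category, since $H^1(L_k)=0$. One intersection point, which we call $x$, lies near $x_\sigma$. The others span $I_\sigma$, by Proposition \ref{central}. By Lemmas \ref{area} and \ref{h}(b), a class $0$ triangle with one of these other corners has negative area, for every $u\in C_\sigma$. So, if the Hamiltonian terms are small:
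\begin{itemize}
\item[$(*)$] There is no holomorphic triangle of class $0$ with corner $y\ne x$ and a side on $T_u$, $u\in C_\sigma$. The same holds if extra inputs are inserted along the three sides.
\end{itemize}

\emph{Constant terms.} These are computed in $\cF(M)$, so we may treat any $j<k$. By $(*)$, the reduction of $r_\sigma$ kills $I_\sigma$. To count the class $0$ triangles with corner $x$, slide the torus within $C_\sigma$ until it passes through $x$. The count does not change, because $0$ is not a sum of nonzero elements of $P_\sigma$. At the end only the constant triangle remains. So $r_\sigma(x)\equiv\pm1$ modulo $\fm$, and (a) holds.

\emph{Linear terms.} Take $(j,k)=(0,k_0)$. Let $p'\in P_\sigma$ be indecomposable, with $p'(v)=0$, and let $y\ne x$. Consider triangles of class $p'$ with corner $y$, in any one-parameter family of tori over $C_\sigma$ and of data as in (F1). Keep the Floer datum of $(L^h_0,L^h_{k_0})$ fixed.

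These triangles cannot degenerate. Since $p'(v)=0$, no component meets $H_v$. This excludes sphere bubbles and discs on the $L^h_k$. A strip between the $L^h_k$ would lie in $M$ and have index zero, so it is excluded by regularity. Any other degeneration splits off a nonzero class of $P_\sigma$. Since $p'$ is indecomposable, it leaves a main component of class $0$, contrary to $(*)$. For the same reason, passing to the minimal model does not alter the coefficient of $z^{p'}$.

We may therefore first make the data independent of the marked points on $D$, and then slide the torus to a general point $u\in C_\sigma\cap U_v$. So $z^{p'}$ has the same coefficient in $r_\sigma(y)$ as in $r_u(y)$. Here $r_u$ is computed with every component of $D$ holomorphic, so its exponents lie in $P_\sigma$.

Let $\theta_0$ be the basis element which is nonzero at $y_\sigma$. Lemma \ref{flux}(b) gives
\[
r_u(\theta_p)=\pm\,r_u(\theta_0)\,r_v(\theta_p),
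\]
and $r_u(\theta_0)$ has constant term $\pm1$, as shown above. Also $r_v(\theta_p)$ is $\pm z^p$ if $p(v)=0$, and is zero otherwise. For $p$ as in (b) we have $\theta_p\in I_\sigma$. So the coefficient of $z^{p'}$ in $r_\sigma(\theta_p)$ is $\pm1$ if $p'=p$, and is zero otherwise. An element of $P_\sigma$ which vanishes at no vertex gives a multiple of $q$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Propositions \ref{recognize} and \ref{chart} produce the dual degeneration $\cY$, which proves (i).

Define a functor $\psi$ on the objects $L_{k_0k}$ as we defined $\psi_0$, now using modules over $A$ and sheaves on $\cY$. It is linear over $\Z[[q]]$, and sends $L_{k_0k}$ to $\cO(k)$. On morphisms it is a map of perfect $\Z[[q]]$-complexes. By Proposition \ref{ff} this map is a quasi-isomorphism modulo $q$, and hence a quasi-isomorphism. The $\cO(k)$ split-generate $\Perf\cY$. Inverting $\psi$ and extending scalars to $R$ gives (ii).

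Clause (iii) is Theorem \ref{B}, together with the existence of $\Omega$.

For (iv), work over $R'=R[q^{-1}]$. The category $\Perf\cY_{R'}$ is smooth and proper, and the morphism complexes of the Fukaya category are perfect. So the embedding has a right adjoint. Let $Z$ be the cone of the counit on some object. It is orthogonal to the image, and remains so over every residue field of $R'$. Over such a field the image split-generates, by (iii) and (F3), so $Z$ vanishes there. Thus $\hom(Z,Z)$ is a perfect $R'$-complex which is acyclic over every residue field. It is therefore acyclic, and $Z=0$.
\end{proof}

\end{document}
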